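\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\SL}{\mathcal S}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathsf L}
\newcommand{\cc}{\mathsf c}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial_t}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1.} \underline{#2}.\ }

\begin{document}

\title{On elastodynamics with unilateral contact and Coulomb friction}
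\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an isotropic, linearly elastic body in two or three dimensions that hits a rigid obstacle. The contact obeys Signorini's condition in displacements and the local Coulomb law, with no viscosity and no regularization. For every positive friction coefficient, and for smooth data of any size with a positive initial gap, we prove that solutions exist on every bounded time interval. They are continuous in the energy space, their contact tractions are integrable functions, both laws hold almost everywhere, and the energy inequality holds up to an arbitrarily small error. There are infinitely many of them. The proof starts from algebraic approximations of implicit monotone relations. It continues by convex integration with surface waves, which move the whole traction onto an open set where the body sticks.
\end{abstract}

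\maketitle

\section{Introduction}

The motion of an elastic body near a rough rigid obstacle is classically described as follows \cite{DL}. Given $\Omega\subset\R^d$, $T>0$, a load $f$ and initial data $u_0,u_1$, one seeks a displacement $u$ and a contact traction $\sigma$ such that
\begin{equation}\label{P}
\begin{aligned}
\pt^2u-\diver\TT(u)&=f&&\text{in }(0,T)\times\Omega,\\
u&=0&&\text{on }(0,T)\times\Gamma_D,\\
\TT(u)\nu&=0&&\text{on }(0,T)\times\Gamma_N,\\
-\TT(u)\nu&=\sigma&&\text{on }(0,T)\times\Gamma_C,\\
(u,\pt u)(0)&=(u_0,u_1)&&\text{in }\Omega.
\end{aligned}
\end{equation}
Here $\TT(u)=\lambda(\diver u)I+\mu(\nabla u+\nabla u^T)$, and $\nu$ is the \emph{inner} unit normal. We split $\sigma=p\nu+\tau$ into normal and tangential parts, and write $u_\tau$ for the tangential part of $u$. The gap is $g=\psi+u\cdot\nu$, where $\psi$ is the distance from the undeformed body to the obstacle. With a friction coefficient $\F>0$, the laws of Signorini and Coulomb on $\Gamma_C$ are
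\begin{gather}
g\ge0,\qquad p\ge0,\qquad pg=0,\label{Sig}\\
|\tau|\le\F p,\qquad \tau\cdot\pt u_\tau=-\F p\,|\pt u_\tau|.\label{Cou}
\end{gather}

If $\Pi_r$ denotes the projection onto the ball of radius $r$, these laws form one implicit equation,
\[
\big(\min\{p,g\},\ \tau-\Pi_{\F p^+}(\tau-\pt u_\tau)\big)=0.
\]
Bul\'\i\v cek, M\'alek and Maringov\'a \cite{BMM} treat parabolic problems with implicit equations whose null set is a maximal monotone graph. They keep the flux as an unknown, make the graph Lipschitz by a linear substitution, and identify the limit through a single scalar product. Two things prevent a direct transfer to \eqref{P}--\eqref{Cou}. Coulomb's law is not monotone, because its threshold contains the unknown $p$. Moreover, the energy estimate gives no compactness for the product $pg$, and no trace of the velocity as a function.

We apply the substitution of \cite{BMM} to two auxiliary monotone relations instead. One of them produces a motion for which $\int_{\Gamma_C}pg$ is uniformly small. The other corrects errors in the equation without moving a prescribed part of the boundary. We then remove the remaining violation of \eqref{Sig}--\eqref{Cou} by adding surface waves. Waves faster than the Rayleigh speed pull thin ridges of the boundary onto the obstacle and concentrate the traction on them. Rayleigh waves running over these ridges stop the slip at their crests. Informally, the outcome is this:
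\begin{quote}
\emph{For all $\F>0$, $T>0$ and all smooth data with a positive initial gap, the problem \eqref{P}--\eqref{Cou} has infinitely many finite-energy solutions.}
\end{quote}

Section~\ref{S2} contains the precise statements and their relation to earlier work. The auxiliary relations are studied in Section~\ref{S3}. Section~\ref{S4} describes the surface waves, Section~\ref{S5} turns them into two perturbation lemmas, and Section~\ref{S6} proves the theorems. A boundary layer expansion is deferred to Appendix~\ref{App}.

\section{Main result}\label{S2}

Let $d\in\{2,3\}$, $\mu>0$ and $d\lambda+2\mu>0$, and let $\Omega$ be a bounded domain of class $C^\infty$. The set $\Gamma_C\subset\partial\Omega$ is nonempty and relatively open, with Lipschitz or empty relative boundary. The set $\Gamma_D$ is closed, possibly empty, and disjoint from $\overline{\Gamma_C}$. The rest of $\partial\Omega$ is $\Gamma_N$. We put $\Sigma:=(0,T]\times\Gamma_C$, with its relative topology, and
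\[
H:=L^2(\Omega;\R^d),\quad V:=\{v\in H^1(\Omega;\R^d);\ v=0\text{ on }\Gamma_D\},\quad
\langle Au,v\rangle:=\int_\Omega\TT(u):\nabla v .
\]
By Korn's inequality, $\|v\|_V^2:=\langle Av,v\rangle+\|v\|_H^2$ is an equivalent norm on $V$. A field $\sigma$ on $\Gamma_C$ acts on test functions by $v\mapsto\int_{\Gamma_C}\sigma\cdot v$. We write $u'=\pt u$ and
\begin{gather*}
E:=C([0,T];V)\cap C^1([0,T];H),\qquad \|u\|_E:=\max_t\big(\|u(t)\|_V+\|u'(t)\|_H\big),\\
\E_u(t):=\tfrac12\|u'(t)\|_H^2+\tfrac12\langle Au(t),u(t)\rangle-\langle f(t),u(t)\rangle+\int_0^t\langle f',u\rangle .
\end{gather*}
Thus $\E_u$ is, up to a constant, the energy minus the work of the load. The data satisfy:
\begin{itemize}
\item[(D1)] $u_0\in V$, $u_1\in H$, $f\in C^1([0,T];V^*)$ and $\psi\in C^\infty(\partial\Omega)$;
\item[(D2)] the \emph{free motion} $u^f\in E$, which solves $u''+Au=f$ with data $u_0,u_1$, has a $C^\infty$ trace on $\overline\Sigma$;
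\item[(D3)] $\psi+u_0\cdot\nu>0$ on $\overline{\Gamma_C}$.
\end{itemize}
Condition (D2) concerns only the linear problem without the obstacle. By local elliptic regularity it holds if $f$ is a smooth body force and the data are compatible to all orders, that is, $u^f\in C^\infty([0,T];V)$. An unstressed body thrown at the obstacle under gravity, with $\Gamma_D=\emptyset$, is an example.

\begin{definition}\label{sol}
A \emph{solution} is a pair $(u,\sigma)\in E\times L^1(\Sigma;\R^d)$ with the following properties.
\begin{itemize}
\item[(a)] $u(0)=u_0$, $u'(0)=u_1$, and for all bounded $v\in V$,
\begin{equation}\label{weak}
\frac{d}{dt}(u',v)_H+\langle Au,v\rangle=\langle f,v\rangle+\int_{\Gamma_C}\sigma\cdot v\quad\text{in }\mathcal D'(0,T).
\end{equation}
\item[(b)] \eqref{Sig} holds a.e.\ in $\Sigma$.
\item[(c)] There is an open set $\OO\subset\Sigma$ such that $\sigma=0$ a.e.\ outside $\OO$, the trace of $u$ satisfies $\pt u_\tau\in L^2(\OO)$, and \eqref{Cou} holds a.e.\ in $\OO$.
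\end{itemize}
\end{definition}

Where $\sigma=0$, the law \eqref{Cou} holds for every value of the slip velocity. This is why that velocity is required to be a function only in $\OO$.

\begin{theorem}\label{main}
Let $\F>0$, $T>0$ and $\delta>0$, and assume (D1)--(D3). Then there are infinitely many solutions such that
\begin{equation}\label{EI}
\E_u(t)+\int_0^t\!\!\int_{\Gamma_C}\F p\,|\pt u_\tau|\le\E_u(0)+\delta\qquad\text{for all }t\in[0,T].
\end{equation}
They satisfy $g=0$ and $\pt u=0$ in $\OO$.
\end{theorem}

We now place the theorem in context.

\smallskip
{\bf\emph{(i)}} The problem goes back to Duvaut and Lions \cite{DL}. The existence theorems known to us all change the model. They prescribe the friction threshold \cite{DL,IK}, or they treat a viscoelastic body with normal compliance \cite{MO}, with nonlocal friction \cite{CS,KS}, or with the contact condition imposed on the velocity \cite{EJK}. Without friction, the scalar wave equation was treated in \cite{LS,Kim}, and a result for the elastic system was announced in \cite{CQ}. Ballard and Iurlano \cite{BI} regard even the frictionless system as unsettled, and describe the problem with Coulomb friction as out of reach; see also \cite{ADG}. To our knowledge, Theorem~\ref{main} is the first existence result for \eqref{P}--\eqref{Cou} with $d\ge2$ that continues general data through impact. It has no upper bound on $\F$.

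\smallskip
{\bf\emph{(ii)}} Steady sliding with large $\F$ is linearly ill-posed \cite{Ren}. Our solutions avoid this instability, since they never slip under load. In particular, the integral in \eqref{EI} vanishes. For the same reason, the theorem holds for every slip- or state-dependent friction coefficient that is bounded below by a positive constant.

\smallskip
{\bf\emph{(iii)}} Several ingredients come from elsewhere. The surface response to a moving load changes sign at the Rayleigh speed \cite{CH}. Relative motion without slip, carried by separation waves, was proposed by Comninou and Dundurs \cite{CD}. The retrograde motion at a wave crest is the principle of the travelling-wave ultrasonic motor. The use of subsolutions, and of staggered boxes to gain at every time, follows De Lellis and Sz\'ekelyhidi \cite{DS}.

\smallskip
{\bf\emph{(iv)}} We do not prove \eqref{EI} with $\delta=0$. Nor do we treat initial contact, or data that merely have finite energy. The solutions are very oscillatory and we do not claim that they are physical. They show that, in the class of Definition~\ref{sol}, the classical laws can be satisfied but do not determine the motion.

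\smallskip
The extent of this non-uniqueness is described by our second result.

\begin{definition}\label{sub}
A \emph{subsolution} is a pair $(u,\sigma)$ with $u\in E$ that satisfies Definition~\ref{sol}(a) and the following conditions:
\begin{itemize}
\item $\sigma$ and the trace of $u$ are smooth on $\overline\Sigma$;
\item $p>0$ in $\Sigma$, $p(0,\cdot)=0$, and $r(\sigma):=\sup_\Sigma|\tau|/p<\F$;
\item $g\ge0$ on $\overline\Sigma$, and the zeros of $g$ in $\overline\Sigma$ form a compact subset of $\Sigma$.
\end{itemize}
Its \emph{defect} is the positive number $J:=\max_t\int_{\Gamma_C}pg$.
\end{definition}

\begin{theorem}\label{hp}
Let $(\bar u,\bar\sigma)$ be a subsolution with defect $J$, and let $\e>0$. Then there is a solution with $g=0$ and $\pt u=0$ in $\OO$ such that
\[
\max_t\|u(t)-\bar u(t)\|_H\le\e,\qquad\|u-\bar u\|_E\le C(\lambda,\mu,\F)\sqrt J .
\]
\end{theorem}

\section{Algebraic $\e$-approximations of two monotone relations}\label{S3}

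In an implicit relation between a force and a kinematic quantity, we add $\e$ times the force to the kinematic quantity. This is the first of the two substitutions in \cite[Definition~4.1]{BMM}, and it is an implicit form of the Yosida approximation. It leads to the following two lemmas.

\begin{lemma}\label{corr}
Let $\Gamma'\subset\Gamma_C$ be compact. There are a compact set $\Gamma''\subset\Gamma_C$ and constants $N_0,C$ with the following property. Let $F\in C^\infty([0,T]\times\overline\Omega;\R^d)$ vanish for $t\le t_0$, where $t_0>0$. Then there are $z\in E$, with smooth trace on $\overline\Sigma$, and a smooth $\varsigma$ supported in $[t_0,T]\times\Gamma''$, such that
\begin{gather*}
z''+Az=F+\varsigma,\qquad z=0\ \text{ for }t\le t_0,\qquad z=0\ \text{ on }[0,T]\times\Gamma',\\
\|z\|_E+\|z\|_{C(\overline\Sigma)}+\|\varsigma\|_{C(\overline\Sigma)}\le C\|F\|_{C^{N_0}} .
\end{gather*}
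\end{lemma}

\begin{lemma}\label{start}
Assume (D1)--(D3). For every $\delta>0$ there is a subsolution with $\tau=0$, $g>0$ on $\overline\Sigma$, $J\le\delta$, and $\E_u(t)\le\E_u(0)+\delta$ for all $t$.
\end{lemma}

Both proofs use the static operator $\mathsf A:=1-\diver\TT$ and its Dirichlet-to-Neumann map $\Lambda$ on $\partial\Omega$. We recall some standard facts (for the calculus, see \cite[Chapter~7]{Tay}). The map $\Lambda$ is a classical elliptic pseudodifferential operator of order one, and $(\Lambda y,y)\ge c\|y\|^2_{H^{1/2}}$. The operator $q\mapsto\nu\cdot\Lambda^{-1}(q\nu)$ has Boussinesq's principal symbol $\frac{\lambda+2\mu}{2\mu(\lambda+\mu)}|\xi|^{-1}$. Hence its kernel $\mathcal N$ is continuous off the diagonal, and
\begin{equation}\label{ker}
\frac{\mathcal N(x,y)}{\mathcal N_0(x,y)}\to\text{const}>0\ \text{ as }|x-y|\to0,\qquad
\mathcal N_0:=\begin{cases}-\log|x-y|,&d=2,\\ |x-y|^{-1},&d=3.\end{cases}
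\end{equation}

\begin{proof}[Proof of Lemma~\ref{corr}]
\step1{Approximation} Choose $\rho\in C^\infty(\partial\Omega;[0,1])$ with $\rho=0$ on $\Gamma'$ and $\rho=1$ outside a compact set $\Gamma''\subset\Gamma_C$. We impose the relation
\begin{equation}\label{rob}
\rho^2\varsigma+(1-\rho^2)z=0 .
\end{equation}
Static problems with such a condition were studied in \cite{Ito}. Replacing $z$ by $z+\e\varsigma$, with $0<\e\le\frac12$, gives the Robin condition
\[
\varsigma=-k_\e z,\qquad k_\e:=(1-\rho^2)/b_\e\ge0,\qquad b_\e:=(1-\e)\rho^2+\e .
\]
The corresponding solution $z_\e$ with zero initial data belongs to $C^\infty([0,T];V)$, vanishes for $t\le t_0$, and is smooth away from $\Gamma_D$. The energy estimate gives $\|\pt^jz_\e\|_E\le C_j\|F\|_{C^j}$, uniformly in $\e$.

\step2{A uniform elliptic estimate} Let $v$ be smooth on $\overline\Omega$, and put $\xi:=-\TT(v)\nu+k_\e v$ on $\partial\Omega$. We claim that for $m\ge1$, uniformly in $\e$,
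\begin{equation}\label{ell}
\|v\|_{H^{m+1}(\Omega)}\le C_m\big(\|\mathsf Av\|_{H^m(\Omega)}+\|\xi\|_{H^{m+1/2}(\partial\Omega)}+\|v\|_{H^1(\Omega)}\big).
\end{equation}
Put $s=m+\frac12$, and let $\|\cdot\|_s$ be the norm of $H^s(\partial\Omega)$. Let $\hat v$ be the trace of $v$. Regularity for the Dirichlet problem gives $\|\TT(v)\nu+\Lambda\hat v\|_s\le C\|\mathsf Av\|_{H^m}$. So, with $P_\e:=b_\e\Lambda+1-\rho^2$, the norm $\|P_\e\hat v\|_s$ is bounded by the right-hand side of \eqref{ell}.

Let $Q:=(1-\Delta_{\partial\Omega})^{s/2}$ act componentwise, and put $y:=Q\hat v$. Commuting $Q$ with $\rho$ twice, we find
\[
Q\rho^2\Lambda Q^{-1}=\rho\Lambda\rho+\rho B_0+B_{-1},\qquad Q\Lambda Q^{-1}=\Lambda+B_0',
\]
where the subscripts denote the orders of the operators. By interpolation, $((\Lambda+B_0')y,y)\ge-C\|y\|_{-1/2}^2$. Therefore
\begin{align*}
(QP_\e\hat v,y)&\ge c\|\rho y\|_{1/2}^2+\|y\|_0^2-C\|\rho y\|_0\|y\|_0-C\|y\|_{-1/2}^2\\
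&\ge\tfrac12\|y\|_0^2-C\|y\|_{-1/2}^2,
\end{align*}
where we used $\|\rho y\|_0^2\le C\|\rho y\|_{1/2}\|y\|_{-1/2}$. One more interpolation gives $\|\hat v\|_s\le C(\|P_\e\hat v\|_s+\|\hat v\|_0)$, and \eqref{ell} follows from Dirichlet regularity.

\step3{Limit $\e\to0$} Suppose that all time derivatives of $z_\e$ are bounded in $H^m_{\rm loc}(\overline\Omega\setminus\Gamma_D)$, uniformly in $t$ and $\e$. By Step~1 this holds for $m=1$. Since $\mathsf Az_\e=z_\e-z_\e''+F$, interior and Neumann regularity bound them in $H^{m+2}$ away from $\Gamma_D\cup\Gamma''$. Apply \eqref{ell} to $\chi\pt^jz_\e$, where $\chi=1$ near $\overline{\Gamma_C}$ and $\chi=0$ near $\Gamma_D$. The commutators with $\chi$ are supported away from $\Gamma_D\cup\Gamma''$, so the supposition holds for $m+1$.

Each of these bounds involves finitely many derivatives of $F$. A subsequence of $z_\e$ thus converges smoothly near $\overline\Sigma$. The limit satisfies \eqref{rob} and all the assertions.
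\end{proof}

\begin{proof}[Proof of Lemma~\ref{start}]
It suffices to obtain $J\le C\delta$ with $C$ independent of $\delta\in(0,1]$. Take $\Psi\in V$ with $\Psi\cdot\nu=\psi$ on $\Gamma_C$, and replace $u,f$ by $u+\Psi$, $f+A\Psi$. This changes $\E_u$ by a constant, so we may assume $\psi=0$. We extend $f$ to $C^1([0,T+1];V^*)$ and set
\[
K:=\{v\in V;\ v\cdot\nu\ge0\text{ on }\Gamma_C\},\qquad K^*:=\{p\in V^*;\ \langle p,v\rangle\ge0\text{ for all }v\in K\}.
\]
In this proof a pressure $p$ is identified with the functional $p\nu$.

Call $u$ an \emph{arc} on $[t_0,t_1]$ if $U:=(u,u')$ is weakly continuous with values in $K\times H$, and:
\begin{itemize}
\item[(C1)] $p:=u''+Au-f$ maps nonnegative test functions of $t$ into $K^*$;
\item[(C2)] $\frac d{dt}(u',u)_H-\|u'\|_H^2+\langle Au-f,u\rangle\le2\delta$ in distributions;
\item[(C3)] there is a nondecreasing function $L$ such that, for $s\le t$,
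\[
e^{L(t)}u(t)-e^{L(s)}u(s)\in K,\qquad\E_u(t)+\delta L(t)\le\E_u(t_0)+\delta L(t_0);
\]
\item[(C4)] $\|U(t)-U(t_0)\|_{V\times H}\le\delta$.
\end{itemize}

\step1{Existence of short arcs} We show that an arc starts from every $(v_0,v_1)\in K\times H$ at every $t_0\le T$, with a length that is uniform on compact sets of data.

Let $\mathcal R:V^*\to V$ be the Riesz map, and let $\e=1/n$. Consider the relations
\begin{equation}\label{cush}
\begin{aligned}
&p\in K^*,&&u'+\ell u+\e\mathcal Rp\in K,&&\langle p,u'+\ell u+\e\mathcal Rp\rangle=0,\\
&\ell\ge0,&&\delta-\langle p,u\rangle+\e\ell\ge0,&&\ell\,(\delta-\langle p,u\rangle+\e\ell)=0 .
\end{aligned}
\end{equation}
For $\e=0$ and constant $\ell$, the first line is a contact condition of the type used in \cite{IK}. The second line adjusts $\ell$ so that $\langle p,u\rangle\le\delta$. For $\e>0$, we solve \eqref{cush} by letting $\ell\ge0$ minimize
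\[
\tfrac1{2\e}\operatorname{dist}_V(u'+\ell u,K)^2+\delta\ell+\tfrac\e2\ell^2,
\]
and putting $\e\mathcal Rp=(\operatorname{Proj}_K-I)(u'+\ell u)$. Then $p$ and $\ell$ depend continuously on $(u,u')$.

Fix a sequence containing dense subsets of $K$ and of $H^1_0(\Omega;\R^d)$. Let $V_n$ be spanned by its first $n$ terms and $v_0$. Let $u_n$ solve the Galerkin system for $u''+Au=f+p$ in $V_n$, starting from $v_0$ and the $H$-projection of $v_1$. By \eqref{cush},
\begin{equation}\label{en}
\E_{u_n}(t)+\int_{t_0}^t\big(\delta\ell_n+\e\ell_n^2+\e\|p_n\|_{V^*}^2\big)=\E_{u_n}(t_0).
\end{equation}
By Gronwall's lemma, $U_n$ and the integral in \eqref{en} are bounded, so $u_n$ exists on $[t_0,T+1]$. In particular, $\e\ell_n\to0$ in $L^2$ and $\e\mathcal Rp_n\to0$ in $L^2(V)$. Since $p_n$ annihilates $H^1_0$, we have $|(u_n'',\phi)_H|\le C\|\phi\|_V$ for $\phi\in V_n\cap H_0^1$. Along a subsequence, therefore, $U_n(t)\rightharpoonup U(t)$ for every $t$, and $U$ is weakly continuous. By Helly's theorem we may also assume that $L_n:=\int_{t_0}^\cdot\ell_n$ converges pointwise to some $L$.

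Testing with the chosen elements of $K$ gives (C1). The inclusion $(e^{L_n}u_n)'+e^{L_n}\e\mathcal Rp_n\in K$ and \eqref{en} give (C3), and hence $u(t)\in K$. Next, \eqref{en} implies
\begin{multline*}
\tfrac12\|u_n'(t)-v_1\|_H^2+\tfrac12\langle A(u_n(t)-v_0),u_n(t)-v_0\rangle\\
\le(v_1-u_n'(t),v_1)_H+\langle Av_0-f(t_0),v_0-u_n(t)\rangle+C(t-t_0).
\end{multline*}
Approximate $v_1$ in $H$ by the chosen elements of $H^1_0$, and $Av_0-f(t_0)$ in $V^*$ by elements of $H$. Since $\|u_n(t)-v_0\|_H\le C(t-t_0)$, we obtain
\[
\limsup_{n\to\infty}\sup_{t_0\le t\le t_1}\|U_n(t)-(v_0,v_1)\|_{V\times H}\to0\quad\text{as }t_1-t_0\to0,
\]
uniformly on compact sets of data. This gives (C4) on a short interval.

For $u_n$, the left-hand side of (C2) equals $\langle p_n,u_n\rangle\le\delta+\e\ell_n$. The term $(u_n',u_n)_H$ and the linear term converge. On a short interval, the other quadratic terms differ from those of $u$ by at most $\delta$ in total, for large $n$. This proves (C2).

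\step2{Finitely many arcs reach $T$} Fix $t_0,\e_0>0$ such that the gap of $u^f$ is at least $2\e_0$ for $t\le t_0$. Put $u=u^f$ on $[0,t_0]$. Continue by arcs on intervals $[t_i,t_{i+1}]$ of length at most one, each at least half as long as the supremum of the possible lengths. Properties (C1) and (C2) hold across junctions, because $u'$ is weakly continuous and $(u',u)_H$ is continuous. Also $\E_u\le\E_u(0)$. Hence $U$ is bounded independently of $\delta$, and the concatenated function $L$ is bounded.

Let $0\le\varrho\in C_c^\infty(0,1)$ have integral one. A subscript $h$ denotes convolution in time with $h^{-1}\varrho(\cdot/h)$. Then $p_h(t)\in K^*$. Put $\phi:=h^{-1}\varrho((t-\cdot)/h)$. By (C2), for $v\in V$,
\[
\langle p_h(t),v\rangle\le2\delta-\int\big(u'-u'(t),(\phi(v-u))'\big)_H+\int\phi\,\langle Au-f,v-u\rangle .
\]
As $u$ is Lipschitz in $H$, the choice $v=u(s)$ yields
\begin{equation}\label{osc}
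0\le\langle p_h(t),u(s)\rangle\le2\delta+C\osc_{[t-h,t]}U\qquad\text{for }s\in[t-h,t].
\end{equation}

Suppose that $t_i\uparrow t_*\le T$. By (C1), $(u',\phi)_H$ is Lipschitz for each $\phi\in H_0^1$, so $U$ has a weak limit at $t_*$. Attach one more arc there, with $L(t_*):=L(t_*-)$. Then \eqref{osc} holds across $t_*$. Moreover, $L$ is continuous at $t_*$, by (C3) and the lower semicontinuity of $\E_u$.

By (C3) and \eqref{osc}, the function $s\mapsto\langle p_h(t),u(s)\rangle+CL(s)$ is nondecreasing on $[t-h,t]$. Hence $\langle p_h,u_h'\rangle\ge-CL_h'$. We insert this in the energy identity for $u_h$ and let $h\to0$. It follows that $\E_u+CL$ is nondecreasing on a set of full measure near $t_*$. Now $\E_u$ is lower semicontinuous, and $\E_u\le\E_u(t_*)$ to the right of $t_*$. Therefore $\limsup_{t\uparrow t_*}\E_u(t)\le\E_u(t_*)$, and so $U(t_i)\to U(t_*)$ strongly. By Step~1, the lengths $t_{i+1}-t_i$ are then bounded below, which is a contradiction.

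Thus finitely many arcs cover $[t_0,T]$. For small $h$, (C4) and \eqref{osc} give $\langle p_h,u_h\rangle\le C\delta$ on $[t_0,T]$.

\step3{Smoothing in time} Extend $u-u^f$ by zero to $t<0$, and put $\hat u:=u^f+(u-u^f)_h$. Then $\hat u''+A\hat u=f+p_h$, and $\hat u=u^f$ for $t\le t_0$. For $t\ge t_0$, the difference $\hat u-u_h=u^f-(u^f)_h$ tends to zero in the energy norm, and by (D2) its trace on $\Gamma_C$ is $O(h)$. Also $\|p_h\|_{V^*}=o(1/h)$ uniformly in $t$, because $u'\in C([0,T];V^*)$. Using Jensen's inequality for the energy, we get, as $h\to0$,
\[
\hat g\ge-Ch,\qquad\langle p_h,\hat u\rangle\le C\delta+o(1),\qquad\E_{\hat u}\le\E_{\hat u}(0)+o(1).
\]

Carry out the same construction once with the gap reduced by $\e_0$, with $\delta=1$ and one small value of $h$. This gives a fixed pair whose true gap is at least $\e_0/2$. Form its convex combination with $(\hat u,p_h)$, giving it the weight $C'h$ with $C'$ large. The cross terms in the defect are $o(1)$.

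For small $h$ we have thus found a pair, again called $(u,p)$, with the following properties. The pressure $p\in C^\infty([0,T];V^*)$ takes values in $K^*$ and vanishes near $t=0$. Moreover, $\langle p,u\rangle\le C\delta$, $\E_u\le\E_u(0)+\delta/2$, and $g\ge\e_1$ for some $\e_1>0$.

\step4{Smoothing in space} By the bipolar theorem, the nonnegative functions in $C_c^\infty(\Gamma_C)$ are dense in $K^*$. Mollifying in time step functions with such values, we find $0\le p^n\in C_c^\infty(\Sigma)$ with $p^n\to p$ in $C^2([0,T];V^*)$. We add $n^{-1}e^{-1/t}q(x)$ to $p^n$, where $q\in C^\infty(\partial\Omega)$ is positive on $\Gamma_C$ and zero elsewhere.

Let $w^n$ solve $w''+Aw=p^n$ with zero data. Its trace is smooth on $\overline\Sigma$, and $w^n\to u-u^f$ in $C^1([0,T];V)\cap C^2([0,T];H)$. It remains to show that the gap $g^n$ of $u^f+w^n$ is positive on $\overline\Sigma$ for large $n$.

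Subtract from $w^n(t)$ the solution of $\mathsf Av=0$ with traction $p^n(t)\nu$ on $\partial\Omega$. The difference is traction-free near $\overline{\Gamma_C}$. It therefore converges there in $H^2\subset C^0$, uniformly in $t$. Thus
\[
g^n(t,x)=\int\mathcal N(x,y)\,p^n(t,y)\,dy+R^n(t,x),\qquad R^n\to R\ \text{ in }C(\overline\Sigma).
\]
Let $(t_n,x_n)\to(t,x)$ in $\overline\Sigma$. The measures $p^n(t_n)$ converge weakly to the nonnegative measure $p(t)$. By \eqref{ker}, $\mathcal N$ is lower semicontinuous and bounded below. As in the principle of descent of potential theory,
\[
\liminf_n g^n(t_n,x_n)\ge g_*(x):=\int\mathcal N(x,y)\,dp(t)(y)+R(t,x).
\]

We have $g_*=g(t)\ge\e_1$ a.e.\ in $\Gamma_C$. Since $\Gamma_C$ has positive lower density at $x$, the means of $|\mathcal N(\cdot,y)|$ over $\Gamma_C\cap B_\rho(x)$ are at most $C(1+|\mathcal N_0(x,y)|)$. If $g_*(x)$ is finite, dominated convergence shows that it is the limit of the means of $g_*$ over these sets. In either case $g_*(x)\ge\e_1$, which completes the proof.
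\end{proof}

\section{Surface waves}\label{S4}

For $2\pi$-periodic functions of $\theta$, let $\HH$ and $|D|=\HH\partial_\theta$ be the Fourier multipliers with symbols $-i\operatorname{sgn}k$ and $|k|$. Recall that
\begin{equation}\label{D}
|D|\Phi(\theta)=\frac1{4\pi}\,\mathrm{p.v.}\!\int_{-\pi}^\pi\frac{\Phi(\theta)-\Phi(\vartheta)}{\sin^2((\theta-\vartheta)/2)}\,d\vartheta .
\end{equation}

A \emph{cell} is an open set $B\Subset\Gamma_C$ with null boundary, compactly contained in a chart whose first coordinate $s$ has a unit surface gradient $e$. Geodesic polar coordinates provide such charts, with any prescribed direction of $e$ at a given point. We use the frame $e,\nu$, completed by $e^\perp$ if $d=3$. A \emph{box} is the product of a relatively open interval of $(0,T]$ and a cell.

For a speed $0<\cc<\sqrt\mu$, put $\varphi:=s-\cc t$. Let $b_\omega$ be periodic and bounded in $L^1(-\pi,\pi)$, and let $\phi\in C_c([0,T]\times B)$. Splitting the integral over $s$ into periods gives
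\begin{equation}\label{avg}
\int_B\phi\,b_\omega(\omega\varphi)-\mean(b_\omega)\int_B\phi\to0\quad\text{as }\omega\to\infty,\ \text{uniformly in }t .
\end{equation}

Put $\alpha:=(1-\cc^2/(\lambda+2\mu))^{1/2}$ and $\beta:=(1-\cc^2/\mu)^{1/2}$, so that $0<\beta<\alpha<1$. Define positive numbers
\[
(Z_1,Z_2,Z_3):=\frac\mu{1-\alpha\beta}\big(\alpha(1-\beta^2),\ 1+\beta^2-2\alpha\beta,\ \beta(1-\beta^2)\big)
\]
and the \emph{impedance matrix} $Z$ by
\begin{equation}\label{Z}
Ze=Z_1e+iZ_2\nu,\qquad Z\nu=-iZ_2e+Z_3\nu,\qquad Ze^\perp=\mu\beta e^\perp .
\end{equation}
A computation gives
\[
\Delta:=Z_1Z_3-Z_2^2=\frac{\mu^2}{1-\alpha\beta}\big(4\alpha\beta-(1+\beta^2)^2\big).
\]
The last bracket equals $2\cc^2(\mu^{-1}-(\lambda+2\mu)^{-1})+O(\cc^4)$, so it is positive for small $\cc$. At the speed $\cc_*$ for which $\beta=\frac14$, it equals $\alpha-(17/16)^2<0$. Hence $\Delta<0$ at $\cc_*$, and $\Delta=0$ at some $\cc_R<\cc_*$, the Rayleigh speed.

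A \emph{variation} is a pair $(w,\varsigma)$ such that $w\in E$ vanishes near $t=0$ and has a smooth trace on $\overline\Sigma$, $\varsigma\in C_c^\infty(\Sigma;\R^d)$, and $w''+Aw=\varsigma$. Near $\partial\Omega$ we write $y$ for the distance to the boundary, and extend boundary functions constantly along normals. We fix a cut-off $0\le\chi(y)\le1$, equal to one near $y=0$ and supported where the Jacobian of these coordinates is at most $2$.

\begin{lemma}\label{wave}
Fix a cell $B$, a speed $\cc$, and compact sets $\KK\subset(0,T]\times B$ and $\Gamma'$ with $B\subset\Gamma'\subset\Gamma_C$. There are constants $N,C$, a compact set $\KK'\subset\Sigma$, and a first-order differential operator $\mathcal Z$ in $(t,x)$, with the following property. Let
\[
X(t,x,\theta)=X_0(t,x)+\re\sum_{k\ge1}X_k(t,x)e^{ik\theta}
\]
be smooth, $\R^d$-valued, and zero for $(t,x)\notin\KK$. For $\omega\ge1$ put
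\[
\epsilon:=\|X_0\|_{C^N}+\sum_{k\ge1}(k\omega)^{-1/2}\|X_k\|_{C^N}.
\]
Then there is a variation $(w,\varsigma)$, with $\varsigma$ supported in $\KK'$, such that
\begin{itemize}
\item[(a)] $w=X(t,x,\omega\varphi)$ on $[0,T]\times\Gamma'$, $|w|\le C\epsilon$ on the rest of $\overline\Sigma$, and $\|w(t)\|_H\le C\epsilon$;
\item[(b)] $\big|\varsigma-\re\sum_{k\ge1}(k\omega ZX_k+\mathcal ZX_k)e^{ik\omega\varphi}\big|\le C\epsilon$ on $\Sigma$;
\item[(c)] $\big\|\nabla_{t,x}w-\chi\re\sum_{k\ge1}k\omega\,e^{ik\omega\varphi}\,Y(k\omega y)X_k\big\|_{L^2(\Omega)}\le C\epsilon$ for all $t$.
\end{itemize}
The entries of $Y(z)$ in the frame depend only on $z,\lambda,\mu,\cc$, and $|Y(z)|\le C(\lambda,\mu,\cc)e^{-\beta z}$.
\end{lemma}

This is proved in Appendix~\ref{App}. The next lemma provides the shape of a ridge. The drift term will allow the ridge to carry a tangential load.

\begin{lemma}\label{prof}
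Let $|\gamma|\le\gamma_0$ and $\LL:=|D|+\gamma\partial_\theta$. There are $c_0,C_0>0$, depending only on $\gamma_0$, such that for every large $M$ some smooth periodic function $\Phi$ satisfies
\begin{itemize}
\item[(a)] $-C_0\le\Phi\le M$ and $\LL\Phi\ge\frac12|\Phi|-C_0$;
\item[(b)] $\Phi=M$ and $\LL\Phi\ge c_0e^M$ on $I_M:=\{|\theta|<c_0e^{-M}\}$;
\item[(c)] $\|\Phi\|_{L^1}+\|\LL\Phi\|_{L^1}\le C_0$, $|k\hat\Phi_k|\le C_0$, and $|\HH\Phi|\le C_0(1+|\Phi|)$;
\item[(d)] $c_0M\le\mean(\Phi\,\LL\Phi)=\sum_k|k||\hat\Phi_k|^2\le C_0M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $l(\theta):=-\log|1-e^{i\theta}|=\sum_{k\ge1}k^{-1}\cos k\theta$, and put $\Phi_0:=(1+\gamma\HH)(l+|D|^{-1}l)$. This function is smooth away from $0$, and $\Phi_0-l$ is bounded. Since $\LL=|D|(1-\gamma\HH)$,
\[
\LL\Phi_0=(1+\gamma^2)(l-\tfrac12)\qquad\text{for }0<|\theta|\le\pi .
\]
Fix a smooth concave function $b$ with $b(z)=z$ for $z\le-2$ and $b(z)=-1$ for $z\ge0$. Put $z(\theta):=\Phi_0(\theta)-M-1$ and $\Phi:=M+1+b(z)$. Then $\Phi$ is smooth, $-C\le\Phi\le M$, and $|\Phi|\le l+C$. On $I_M$ we have $z>0$, and hence $\Phi=M$, if $c_0$ is small.

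We argue as for the C\'ordoba--C\'ordoba inequality \cite{CC}. By \eqref{D}, for $\theta\ne0$,
\begin{gather*}
\LL\Phi(\theta)=b'(z(\theta))\,\LL\Phi_0(\theta)+\frac1{4\pi}\int_{-\pi}^\pi\frac{n(\theta,\vartheta)}{\sin^2((\theta-\vartheta)/2)}\,d\vartheta,\\
n(\theta,\vartheta):=b(z(\theta))+b'(z(\theta))\big(z(\vartheta)-z(\theta)\big)-b(z(\vartheta))\ge0 .
\end{gather*}
If $b'(z(\theta))\ge\frac12$, the first term is at least $\frac12|\Phi|-C$. Suppose instead that $b'(z(\theta))<\frac12$. Then $|\theta|\le Ce^{-M}$. For $C'e^{-M}\le|\vartheta|\le\pi$ we have $z(\vartheta)\le-4$. Since $b(z)-zb'(z)\ge b(0)=-1$, it follows that $n\ge-1+\frac12|z(\vartheta)|\ge1$ for such $\vartheta$. Thus $\LL\Phi(\theta)\ge ce^M$. This proves (a) and (b).

The function $\LL\Phi$ has mean zero and is bounded below, so it is bounded in $L^1$. This bounds $k\hat\Phi_k$. It also bounds $\HH\Phi+\gamma\Phi$, whose derivative is $\LL\Phi$ and whose mean is bounded. We obtain (c) and the upper bound in (d). For the lower bound, note that $(\Phi+C_0)(\LL\Phi+C_0)$ is nonnegative, and that its integral over $I_M$ is at least $cM$.
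\end{proof}

\section{Closing the gap and stopping the slip}\label{S5}

From now on, constants denoted by $c$ or $C$, with or without indices, depend only on $\lambda,\mu,\F$. The symbols $O(\cdot)$ and $o(1)$ refer to $\omega\to\infty$. They are uniform in $(t,x)$, but may depend on everything chosen before $\omega$.

When we perturb a subsolution by Lemma~\ref{corr} or Lemma~\ref{wave}, we choose $\Gamma'$ to contain all cells in use, and a neighbourhood of the spatial projection of $\{g=0\}$. The trace is then prescribed exactly over $\Gamma'$. On the rest of $\overline\Sigma$ the gap has a positive lower bound, so small errors keep it positive. Similarly, errors in the traction are supported in a fixed compact subset of $\Sigma$, where $p$ has a positive lower bound.

\begin{lemma}\label{close}
There are $c_1\in(0,1)$ and $C_1$ with the following property. Let $(u,\sigma)$ be a subsolution, let $m:=\int_{\{g>0\}}p$, and let $\e>0$. Then there are a subsolution $(\tilde u,\tilde\sigma)$ and an open set $\SL\Subset\Sigma\cap\{g>0\}$ such that
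\begin{itemize}
\item[(a)] $\tilde u=u$ and $|\tilde\sigma-\sigma|\le\e$ on $\{g=0\}$, and $\int_{\{g>0\}}\tilde p\le m+\e$;
\item[(b)] $r(\tilde\sigma)\le r(\sigma)+\e$ and $\tilde J\le(1-c_1)J$;
\item[(c)] $\|\tilde u-u\|_E\le C_1\sqrt J$ and $\max_t\|\tilde u-u\|_H\le\e$;
\item[(d)] $\tilde g=0$ and $|\pt\tilde u|\le C_1\tilde p$ in $\SL$, and $\int_\SL\tilde p\ge c_1m$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{stick}
There are $\eta_*>0$ and $C_2$ with the following property. Let $(u,\sigma)$ be a subsolution with $g=0$ and $|\pt u|\le C_1p$ in a nonempty open set $\SL\Subset\Sigma$. Let $\e>0$ and $0<\eta\le\eta_*$, with $r(\sigma)+C_2\eta^2<\F$. Then there are a subsolution $(\tilde u,\tilde\sigma)$ and an open set $\OO'\subset\SL$ with null boundary such that
\begin{itemize}
\item[(a)] $\tilde u=u$ on $\{g=0\}\setminus\SL$, and $\|\tilde u-u\|_E+\|\tilde u-u\|_{C(\overline\Sigma)}\le\e$;
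\item[(b)] $|\tilde\sigma-\sigma|\le(C_2\eta^2\mathbf 1_\SL+\e)\,p$ and $r(\tilde\sigma)\le r(\sigma)+C_2\eta^2$;
\item[(c)] $\tilde g=0$ and $\pt\tilde u=0$ in $\OO'$, and $\int_{\OO'}p\ge\frac\eta4\int_\SL p$.
\end{itemize}
\end{lemma}

In the second lemma, a fraction of order $\eta$ of the load is made to stick, while $r(\sigma)$ increases only by a multiple of $\eta^2$. This difference of orders will keep the iteration inside the Coulomb cone.

\begin{proof}[Proof of Lemma~\ref{close}]
We may assume that $r(\sigma)+\e<\F$.

\step1{Boxes} We choose finitely many disjoint boxes $Q\Subset\Sigma\cap\{g>0\}$ and smaller boxes $Q'\Subset Q$. On each $Q$ we require
\[
p_Q\le p\le2p_Q,\qquad g_Q\le g\le2g_Q,\qquad|\tau/p-r_Q|\le\e/4 .
\]
Here $p_Q,g_Q$ are positive constants, and $r_Q$ is a tangent field, constant in the frame, with $|r_Q|\le r(\sigma)$. For $\mathcal U:=\bigcup Q'$ we require
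\begin{equation}\label{cover}
\int_{\mathcal U}p\ge\frac m2,\qquad\int_{\Gamma_C}(1-\mathbf 1_{\mathcal U})\,pg\le\frac J2\quad\text{for every }t .
\end{equation}

To achieve this, first choose a compact subset of $\Sigma\cap\{g>0\}$ that satisfies \eqref{cover} with $3m/4$ and $J/4$. It exists because $p(0,\cdot)=0$. Cover its spatial projection, up to a null set, by small disjoint cells. Over each cell, divide $(0,T]$ into short intervals, using different division points for different cells. Keep the boxes that meet the compact set. Then remove thin margins around the lateral boundaries and the division points, but none at $t=T$. At any given time, only the lateral margins and at most one cell are lost. This gives \eqref{cover}.

In each $Q$, fix a cut-off $0\le\zeta\le1$ that equals one on $Q'$ and is the square of a smooth function.

\step2{The perturbation} We use the speed $\cc_*$. In a box $Q$, put $\kappa:=-Z_1/\Delta>0$ and $\gamma:=Z_2(r_Q\cdot e)/Z_1$, so that $|\gamma|\le C$. By \eqref{Z}, $\nu\cdot Z^{-1}(\nu+r_Q)=-\kappa(1-i\gamma)$. Hence
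\[
a:=\frac{1+i\gamma}{\kappa(1+\gamma^2)}\,Z^{-1}(\nu+r_Q)\qquad\text{satisfies}\qquad a\cdot\nu=-1 .
\]
Define $M$, which is proportional to $\omega$, by
\[
\frac{\omega}{M\kappa(1+\gamma^2)}=\frac{p_Q}{4C_0g_Q}.
\]
Take $\Phi$ from Lemma~\ref{prof}, and apply Lemma~\ref{wave} to
\[
X:=\frac{\zeta g}M\big(\Phi\re a-\HH\Phi\,\im a\big),\qquad X_k=\frac{2\zeta g}M\,\hat\Phi_k\,a\quad(k\ge1).
\]
By Lemma~\ref{prof}(c), $\epsilon=O(1/\omega)$. We obtain $(\tilde u,\tilde\sigma)$ by adding the variations from all boxes to $(u,\sigma)$. Below, periodic functions are evaluated at $\omega\varphi$. In $Q$ we have the exact formula
\begin{equation}\label{newgap}
\tilde g=g\,(1-\zeta\Phi/M)\ge0 .
\end{equation}

\step3{The traction} The symbol of $\LL$ is $k(1+i\gamma)$ for $k>0$. So the terms containing $Z$ in Lemma~\ref{wave}(b) add up to $q\,(\nu+r_Q)$, where
\[
q:=\frac{p_Q\,\zeta g}{4C_0g_Q}\,\LL\Phi .
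\]
We put $q=0$ outside the boxes. By Lemma~\ref{prof}(a),
\begin{equation}\label{low}
p+q\ge\tfrac12p+c\,p_Q\,\zeta|\Phi|\qquad\text{in }Q .
\end{equation}

The operator $\mathcal Z$ has order one, and $|\nabla_{t,x}\zeta|=O(\sqrt\zeta)$. Hence the terms containing $\mathcal Z$ add up to
\[
O\big(\omega^{-1}\sqrt\zeta\,(1+|\Phi|+|\HH\Phi|)\big)=O(\omega^{-1/2})\,(1+\zeta|\Phi|),
\]
where we used Lemma~\ref{prof}(c) and $|\Phi|=O(\omega)$. Together with \eqref{low}, this gives
\begin{equation}\label{trac}
\tilde\sigma=\sigma+q\,(\nu+r_Q)+o(1)\,(p+q)\qquad\text{on }\Sigma .
\end{equation}
In each box, $|\tau+qr_Q|\le|r_Q|(p+q)+\e p/4\le(r(\sigma)+\e/2)(p+q)$. So for large $\omega$ we have a subsolution with $r(\tilde\sigma)\le r(\sigma)+\e$. Since $\LL\Phi$ has mean zero, (a) follows from \eqref{trac} and \eqref{avg}.

\step4{Defect and energy} Write $j(t):=\int_{\Gamma_C}pg$. The functions $\Phi$, $\LL\Phi$ and $\Phi\,\LL\Phi/M$ are bounded in $L^1$. By \eqref{newgap}, \eqref{trac}, \eqref{avg} and Lemma~\ref{prof}(d),
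\begin{align*}
\int_{\Gamma_C}\tilde p\tilde g&=j(t)-\sum_Q\frac{p_Q\mean(\Phi\,\LL\Phi)}{4C_0g_QM}\int_{\Gamma_C}\zeta^2g^2+o(1)\\
&\le j(t)-c\sum_Q\int_{\Gamma_C}\zeta^2pg+o(1),
\end{align*}
with $0<c<1$. By \eqref{cover}, this is at most $(1-c/2)J+o(1)$. This completes (b).

In the frame, the main term in Lemma~\ref{wave}(c) has the form $\chi\zeta g\,\Xi(\omega\varphi,y)$. By Parseval's identity, the periodic function $\int_0^\infty|\Xi(\cdot,y)|^2dy$ has mean at most
\[
C\omega M^{-2}\sum_k|k||\hat\Phi_k|^2\le C\omega/M\le Cp_Q/g_Q .
\]
The main terms of different boxes have disjoint supports. So \eqref{avg} gives $\|\nabla_{t,x}(\tilde u-u)(t)\|_{L^2}^2\le Cj(t)+o(1)$. With Lemma~\ref{wave}(a), this proves (c).

\step5{The contact set} Let $\SL$ be the union of the sets $Q'\cap\{\omega\varphi\in I_M+2\pi\mathbb Z\}$. There $\tilde g=0$ and $\Phi'=0$, so that $(\HH\Phi)'=\LL\Phi$. Differentiating the trace gives $|\pt\tilde u|\le Cq+O(1)$ in $\SL$. By Lemma~\ref{prof}(b), $\inf_\SL q\to\infty$, and hence $|\pt\tilde u|\le C_1\tilde p$ in $\SL$. Finally, $\int_{I_M}\LL\Phi\ge2c_0^2$. By \eqref{avg} and \eqref{cover}, $\int_\SL\tilde p\ge c\int_{\mathcal U}p\ge c_1m$ for large $\omega$.
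\end{proof}

\begin{proof}[Proof of Lemma~\ref{stick}]
\step1{A Rayleigh wave with flat crests} We use the speed $\cc=\cc_R$. Then $Z$ annihilates $\nu+i(Z_2/Z_1)e$. Fix a smooth, even, periodic function $G\ge0$ that vanishes on $[-1,1]$ but not identically. Put $\Theta_0:=-(Z_2/Z_1)\HH G$. All Fourier coefficients of $\Theta_0e+G\nu$ with $k\ge1$ lie in the kernel of $Z$.

The function $\Theta_0$ is odd, and $\Theta_0'(0)>0$ by \eqref{D}. We normalize $G$ so that $\Theta_0(\theta)=\theta+O(\theta^3)$. Let $\phi\in C_c^\infty(-2,2)$ equal one on $[-1,1]$, and define a periodic function by
\[
\Theta(\theta):=\Theta_0(\theta)+\phi(\theta/\eta)\,(\theta-\Theta_0(\theta)),\qquad|\theta|\le\pi .
\]
Then $\Theta(\theta)=\theta$ for $|\theta|\le\eta$. The Fourier coefficients of $\Theta-\Theta_0$ are bounded by $C\min\{\eta^4,\eta|k|^{-3}\}$. Therefore
\begin{equation}\label{eta2}
\sum_k|k|\,|\hat\Theta_k-(\hat\Theta_0)_k|\le C\eta^2 .
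\end{equation}

\step2{The perturbation} In $\SL$ the velocity $\pt u$ is tangential, because $g=0$ there. Choose finitely many disjoint boxes $Q\Subset\SL\cap\{t<T\}$, and boxes $Q'\Subset Q$ that together carry at least nine tenths of $\int_\SL p$. In each box, let $e$ point along $\pt u$ at one point. If the boxes are small, then
\[
|\pt u-v_Qe|\le\eta^2p,\qquad0\le v_Q\le2C_1p\qquad\text{in }Q
\]
for some constant $v_Q$. Let $0\le\zeta\le1$ be a cut-off in $Q$ that equals one on $Q'$. Apply Lemma~\ref{wave} to
\[
X(t,x,\theta):=\zeta\,\Big[u\Big(t+\frac{\Theta(\theta)}{\cc\omega},x\Big)-u(t,x)+\frac{v_Q}{\cc\omega}\,G(\theta)\,\nu\Big],
\]
and add the variations from all boxes to $(u,\sigma)$. For large $\omega$ the shifted points lie in $\SL$, so $X\cdot\nu\ge0$ and the gap stays nonnegative. In every $C^m$ norm,
\[
\cc\omega X=\zeta v_Q(\Theta_0e+G\nu)+\zeta\big[v_Q(\Theta-\Theta_0)e+\Theta\,(\pt u-v_Qe)\big]+O(1/\omega).
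\]

Hence $\epsilon=O(1/\omega)$, and the main term in Lemma~\ref{wave}(c) is $O(\omega^{-1/2})$ in $L^2$. This proves (a). In Lemma~\ref{wave}(b), the first term above is annihilated by $Z$. The second contributes at most $C\eta^2p$, by \eqref{eta2}. All other contributions are $O(1/\omega)$. For small $\eta_*$ and large $\omega$, this gives (b) and shows that $(\tilde u,\tilde\sigma)$ is a subsolution.

\step3{The stick set} Let $\OO'$ be the union of the sets $Q'\cap\{|\omega\varphi-2\pi n|<\eta\}$, $n\in\mathbb Z$. On such a set $G=0$, $\tilde g=0$, and
\[
\tilde u(t,x)=u\Big(t+\frac{\omega\varphi-2\pi n}{\cc\omega},x\Big)=u\Big(\frac{s(x)}\cc-\frac{2\pi n}{\cc\omega},x\Big).
\]
The right-hand side does not depend on $t$. By \eqref{avg}, $\int_{\OO'}p$ tends to $\frac\eta\pi\sum_Q\int_{Q'}p$, which exceeds $\frac\eta4\int_\SL p$. This proves (c).
\end{proof}

\section{Proofs of Theorems~\ref{hp} and~\ref{main}}\label{S6}

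\begin{proof}[Proof of Theorem~\ref{hp}]
\step1{Iteration} Put $\eta_n:=\eta_0n^{-2/3}$ for $n\ge1$. We choose $\eta_0\le\min\{\eta_*,1\}$ so small that
\begin{equation}\label{eta0}
r(\bar\sigma)+2C_2\sum_n\eta_n^2<\F,\qquad C_2\eta_0\le\tfrac18,\qquad C_2\eta_0^2\le\tfrac{c_1}4 .
\end{equation}
We construct subsolutions $(u^n,\sigma^n)$, with defects $J_n$, and increasing open sets $\OO_n\Subset\Sigma$ with null boundary, such that $g^n=0$ and $\pt u^n=0$ in $\OO_n$. We start from $(u^1,\sigma^1)=(\bar u,\bar\sigma)$ and $\OO_1=\emptyset$, and write
\[
m_n:=\int_{\Sigma\setminus\OO_n}p^n>0 .
\]

The passage from $n$ to $n+1$ has three parts. First we open the gap slightly outside $\overline{\OO_n}$. Choose $0\le\phi\in C_c^\infty(\Sigma\setminus\overline{\OO_n})$ with $\int_{\{\phi>0\}}p^n>m_n/2$. Extend $\phi\nu$ into $\Omega$ as $\chi(y)\phi\nu$, and correct the extension to a variation by Lemma~\ref{corr}. Adding a small positive multiple of this variation gives a subsolution with $\int_{\{g>0\}}p\ge m_n/2$, whose trace on $\OO_n$ is unchanged.

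Second, we apply Lemma~\ref{close}. The resulting set $\SL$ is disjoint from $\OO_n$ and carries a pressure of total mass at least $c_1m_n/2$. The mass outside $\OO_n$ has increased by an arbitrarily small amount.

Third, we apply Lemma~\ref{stick} with $\eta=\eta_n$, and put $\OO_{n+1}:=\OO_n\cup\OO'$. Up to an arbitrarily small error, this lowers the mass outside the stick set by at least $(\eta_n/4-C_2\eta_n^2)\,c_1m_n/2\ge c_1\eta_nm_n/16$.

Choose the three small parameters one after another. Using \eqref{eta0}, we obtain $u^{n+1}=u^n$ on $\OO_n$, and
\begin{align*}
m_{n+1}&\le(1-c_1\eta_n/20)\,m_n,& J_{n+1}&\le(1-c_1/2)\,J_n,\\
r(\sigma^{n+1})&\le r(\sigma^n)+2C_2\eta_n^2,&\|u^{n+1}-u^n\|_E&\le2C_1\sqrt{J_n},\\
\int_{\OO_n}|\sigma^{n+1}-\sigma^n|&\le2^{-n},&\max_t\|u^{n+1}-u^n\|_H&\le2^{-n}\e .
\end{align*}
The first condition in \eqref{eta0} ensures that Lemma~\ref{stick} applies at every stage.

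\step2{Convergence} The defects decay geometrically. Hence $u^n\to u$ in $E$, and $u$ satisfies both asserted estimates. Next, $m_n\le Cm_1\exp(-c\eta_0n^{1/3})$ is summable, and
\[
\|\sigma^{n+1}-\sigma^n\|_{L^1(\Sigma)}\le2^{-n}+(1+\F)(m_n+m_{n+1}).
\]
So $\sigma^n\to\sigma$ in $L^1(\Sigma)$. Equation \eqref{weak}, the initial conditions, and the inequalities $g\ge0$ and $|\tau|\le\F p$ pass to the limit.

\step3{The contact laws} Let $\OO:=\bigcup_n\OO_n$. Since $\int_{\Sigma\setminus\OO}p^n\le m_n\to0$, we have $p=0$, and hence $\sigma=0$, a.e.\ outside $\OO$. On $\OO_n$ the trace of $u$ equals that of $u^n$. Thus $g=0$ and $\pt u=0$ in $\OO$. It follows that \eqref{Sig} holds a.e.\ in $\Sigma$, and \eqref{Cou} holds a.e.\ in $\OO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the subsolution $(\bar u,\bar\sigma)$ of Lemma~\ref{start}, with $\delta'\le1$ in place of $\delta$. By Gronwall's lemma, $\|\bar u\|_E$ is bounded independently of $\delta'$. Theorem~\ref{hp} gives solutions $u_k$ with $\|u_k-\bar u\|_E\le C\sqrt{\delta'}$ and $u_k\to\bar u$ in $C([0,T];H)$. Their frictional dissipation is zero, so they satisfy \eqref{EI} if $\delta'$ is small.

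The displacement determines the traction through \eqref{weak}, and $\bar p\bar g>0$ in $\Sigma$. Hence no $u_k$ equals $\bar u$. Since $u_k\to\bar u$, infinitely many of the $u_k$ are distinct.
\end{proof}

\appendix
\section{Boundary layers}\label{App}

\begin{proof}[Proof of Lemma~\ref{wave}]
\step1{The leading operator} Let $\mathcal L:=\pt^2-\diver\TT$, and let $x'$ be the boundary point nearest to $x$. Consider profiles
\[
W(t,x',z)=W^\alpha e^{-\alpha z}+W^\beta e^{-\beta z},
\]
where $W^\alpha,W^\beta$ are polynomials in $z$ whose coefficients are smooth, $\mathbb C^d$-valued, and supported in $\KK$. Expand the coefficients of $\mathcal L$ in powers of $y=z/\varpi$. This gives, to any finite order in $\varpi\ge1$,
\[
\mathcal L\big(e^{i\varpi\varphi}W(t,x',\varpi y)\big)\sim e^{i\varpi\varphi}\sum_{j\ge0}\varpi^{2-j}(L_jW)(t,x',\varpi y).
\]
Each $L_j$ preserves the class of profiles, and contains at most $j$ derivatives in $(t,x')$. The operator $L_0$ results from replacing $\pt$ by $-i\cc$ and $\nabla$ by $ie+\nu\partial_z$. In the frame, it is a second-order system in $z$ with constant coefficients and an invertible leading matrix. Its decaying solutions are spanned by
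\[
(ie-\alpha\nu)e^{-\alpha z},\qquad(\beta e+i\nu)e^{-\beta z},\qquad e^\perp e^{-\beta z},
\]
the last one being absent if $d=2$. Their values at $z=0$ form a basis, because $\alpha\beta\ne1$. Their leading tractions $-\TT\nu$ at $z=0$ are, respectively,
\[
\mu\big(2i\alpha e-(1+\beta^2)\nu\big),\qquad\mu\big((1+\beta^2)e+2i\beta\nu\big),\qquad\mu\beta e^\perp .
\]
These are the images of the boundary values under the matrix \eqref{Z}.

\step2{One frequency} By undetermined coefficients, $L_0W=F$ is solvable in the class of profiles for every profile $F$. The value $W|_{z=0}$ can be prescribed, and $W$ depends linearly on the data. Given a smooth amplitude $a$ supported in $\KK$, solve
\[
L_0W_0=0,\quad W_0|_{z=0}=a;\qquad L_0W_j=-\sum_{i=1}^jL_iW_{j-i},\quad W_j|_{z=0}=0\quad(j\ge1).
\]
With $N_0$ from Lemma~\ref{corr}, put
\[
W^\varpi[a]:=\chi(y)\,e^{i\varpi\varphi}\sum_{j=0}^{N_0+2}\varpi^{-j}\,W_j(t,x',\varpi y).
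\]

Its trace is exactly $ae^{i\varpi\varphi}$. Derivatives of $\chi$ produce only exponentially small terms. For a suitable $N$, the following estimates hold with constants proportional to $\|a\|_{C^N}$:
\begin{gather*}
\|\mathcal LW^\varpi[a]\|_{C^{N_0}}=O(\varpi^{-1}),\qquad-\TT(W^\varpi[a])\nu=(\varpi Za+\mathcal Za)e^{i\varpi\varphi}+O(\varpi^{-1}),\\
|W^\varpi[a]|+\big|\nabla_{t,x}W^\varpi[a]-\chi\,\varpi e^{i\varpi\varphi}\,Y(\varpi y)a\big|=O(e^{-\beta\varpi y/2}).
\end{gather*}
Here $Ya:=(-i\cc W_0,\ iW_0\otimes e+\partial_zW_0\otimes\nu)$. The term $\mathcal Za$ involves only $\partial_zW_1$ and derivatives of $W_0$ of order at most one, so $\mathcal Z$ has order one. The last error is $O(\varpi^{-1/2})$ in $L^2(\Omega)$.

\step3{Summation and correction} The series
\[
W:=\chi X_0+\re\sum_{k\ge1}W^{k\omega}[X_k]
\]
converges in $C^\infty$, and $\|\mathcal LW\|_{C^{N_0}}\le C\epsilon$. The traction of $W$ is supported in $\KK$. Let $(z,\varsigma_z)$ be given by Lemma~\ref{corr} with $F=-\mathcal LW$. Then $w:=W+z$ and $\varsigma:=-\TT(W)\nu+\varsigma_z$ form a variation that satisfies (a)--(c).
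\end{proof}

\begin{thebibliography}{99}
\bibitem{ADG} A.~Aimi, G.~Di Credico and H.~Gimperlein, \emph{Space-time boundary elements for frictional contact in elastodynamics}, arXiv:2405.08566.
\bibitem{BI} P.~Ballard and F.~Iurlano, \emph{Existence results for the time-incremental elastic contact problem with Coulomb friction in 2D}, arXiv:2303.16298.
\bibitem{BMM} M.~Bul\'\i\v cek, J.~M\'alek and E.~Maringov\'a, \emph{On nonlinear problems of parabolic type with implicit constitutive equations involving flux}, Math. Models Methods Appl. Sci. 31 (2021).
\bibitem{CQ} M.~T. Cao and P.~Quintela, \emph{Existence of solutions for a dynamic Signorini's contact problem}, C. R. Math. 343 (2006), 355--360.
\bibitem{CS} M.~Cocou and G.~Scarella, \emph{Analysis of a dynamic unilateral contact problem for a cracked viscoelastic body}, Z. Angew. Math. Phys. 57 (2006), 523--546.
\bibitem{CH} J.~Cole and J.~Huth, \emph{Stresses produced in a half plane by moving loads}, J. Appl. Mech. 25 (1958).
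\bibitem{CD} M.~Comninou and J.~Dundurs, \emph{Can two solids slide without slipping?}, Int. J. Solids Struct. 14 (1978).
\bibitem{CC} A.~C\'ordoba and D.~C\'ordoba, \emph{A pointwise estimate for fractionary derivatives with applications to partial differential equations}, Proc. Natl. Acad. Sci. USA 100 (2003).
\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi, Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{DL} G.~Duvaut and J.-L. Lions, \emph{Les in\'equations en m\'ecanique et en physique}, Dunod, 1972.
\bibitem{EJK} C.~Eck, J.~Jaru\v sek and M.~Krbec, \emph{Unilateral Contact Problems: Variational Methods and Existence Theorems}, CRC Press, 2005.
\bibitem{Ito} H.~Ito, \emph{On certain mixed-type boundary-value problems of elastostatics}, Tsukuba J. Math. 14 (1990).
\bibitem{IK} H.~Itou and T.~Kashiwabara, \emph{Unique solvability of a crack problem with Signorini-type and Tresca friction conditions in a linearized elastodynamic body}, arXiv:2207.00121.
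\bibitem{Kim} J.~U. Kim, \emph{A boundary thin obstacle problem for a wave equation}, Comm. Partial Differential Equations 14 (1989).
\bibitem{KS} K.~Kuttler and M.~Shillor, \emph{Dynamic contact with Signorini's condition and slip rate dependent friction}, Electron. J. Differential Equations 2004, No.~83, 1--21.
\bibitem{LS} G.~Lebeau and M.~Schatzman, \emph{A wave problem in a half-space with a unilateral constraint at the boundary}, J. Differential Equations 53 (1984).
\bibitem{MO} J.~A.~C. Martins and J.~T. Oden, \emph{Existence and uniqueness results for dynamic contact problems with nonlinear normal and friction interface laws}, Nonlinear Anal. 11 (1987).
\bibitem{Ren} M.~Renardy, \emph{Ill-posedness at the boundary for elastic solids sliding under Coulomb friction}, J. Elasticity 27 (1992).
\bibitem{Tay} M.~E. Taylor, \emph{Partial Differential Equations II}, Springer, 1996.
\end{thebibliography}

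\end{document}
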